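\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{Lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{hyp}[theo]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Hi}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Po}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\ee}{\mathbf e}
\newcommand{\av}{\mathbf a}
\newcommand{\cc}{\mathbf c}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}

\title[Exchange splitting of many-electron systems]
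{The exchange splitting of two distant many-electron atoms or molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coulomb Hamiltonian, exchange interaction, tunneling, Agmon estimates,
WKB functions, spin density}

\begin{document}

\begin{abstract}
We study the Coulomb Hamiltonian of two neutral open-shell atoms or molecules,
with any number of electrons, at a large distance $R$. Under spectral
assumptions on the separate systems, the lowest eigenvalues obey Heisenberg's
interval rule. For equal ionization energies $\alpha^2/2$ we prove the law
$R^{7/(2\alpha)-1}e^{-2\alpha R}$ of Smirnov and Chibisov for the exchange
constant. Its coefficient is an explicit multiple of the product of the tail
amplitudes of the two spin densities.
\end{abstract}

\maketitle

\section{Introduction}

We want to determine how strongly the spins of two distant atoms or molecules
are coupled, starting from the Schr\"odinger operator with all electrons and the
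Pauli principle. Each of the two systems $X\in\{A,B\}$ is given by finitely many
fixed nuclei, with positions $c_{X,l}\in\R^3$ and charges $Z_{X,l}>0$ whose sum
$n_X$ is an integer. With $k$ electrons, its Hamiltonian in atomic units is
\[
h^X_k=\sum_{i=1}^k\Bigl(-\tfrac12\Delta_i+v_X(x_i)\Bigr)+\sum_{i<j}\frac1{|x_i-x_j|},
\qquad v_X(x)=-\sum_l\frac{Z_{X,l}}{|x-c_{X,l}|},
\]
acting on $\Hi_k=\bigwedge^kL^2(\R^3;\C^2)$. We fix a unit vector $\ee$, place
$A$ at $a=0$ and $B$ at $b=R\ee$, and consider on $\Hi_N$, $N=n_A+n_B$, the
operator
\begin{equation}\label{H}
H=\sum_{i=1}^N\Bigl(-\tfrac12\Delta_i+v_A(x_i-a)+v_B(x_i-b)\Bigr)
+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{l,l'}\frac{Z_{A,l}Z_{B,l'}}{|c_{A,l}-c_{B,l'}-b|}\,.
\end{equation}
At $R=\infty$ the ground state energy does not depend on the relative
orientation of the spins of $A$ and $B$. At finite $R$ two electrons can tunnel
past each other, and this splits the level.

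Herring \cite{He} argued that the splitting is described by Heisenberg's
operator $J\,\mathbf S_A\cdot\mathbf S_B$, that $J$ is a flux through a
hypersurface in configuration space, and that the Heitler--London method does
not give its true size. Gor'kov and Pitaevskii \cite{GP} and Herring and Flicker
\cite{HF} evaluated the flux for two hydrogen atoms. Smirnov and Chibisov
\cite{SC} did so for alkali atoms, treated as one valence electron outside a
core, and found $J\sim\mathrm{const}\cdot R^{7/(2\alpha)-1}e^{-2\alpha R}$. See
\cite{CJ} for later extensions. These derivations are formal, and even the power
of $R$ has been disputed \cite{BDC,SP}.

On the rigorous side, Morgan and Simon \cite{MS} expanded the eigenvalues in
powers of $1/R$, and Anapolitanos and Sigal \cite{AS} derived the van der Waals
law. Expansions of this kind do not see $J$. Harrell \cite{Ha} found the
splitting for the one-electron ion $\mathrm H_2^+$. We know of no proof of an
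asymptotic formula for $J$ between neutral many-electron systems, and it is the
purpose of this paper to give one.

We set $E^X_k=\inf\spec h^X_k$, $E^X_0=0$ and $E_\infty=E^A_{n_A}+E^B_{n_B}$.
The ionization energies $I_X=E^X_{n_X-1}-E^X_{n_X}$ are positive (Theorem
\ref{HVZ}). We write
\[
I=\min(I_A,I_B)=\frac{\alpha^2}2,\qquad \nu=\frac1{2\alpha},\qquad
\phi(r)=r^{2\nu-1}e^{-\alpha r}.
\]

\begin{hyp}\label{hyp}
For $X=A,B$,
\begin{enumerate}
\item[(a)] the ground state space $\E_X$ of $h^X_{n_X}$ is a single spin
multiplet, of spin $s_X\ge\frac12$;
\item[(b)] $E^X_k+kI>E^X_{n_X}+n_XI$ for all $0\le k\le N$ with
$k\notin\{n_X-1,n_X\}$.
\end{enumerate}
\end{hyp}

Part (a) excludes orbital degeneracy. For two copies of the same system, (b)
says that removing several electrons costs more than $I$ per electron, while
adding electrons gains less than $I$ per electron. Assumptions of both kinds are
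customary in the theory of van der Waals forces \cite{AS}.

Our first result concerns the form of the splitting.

\begin{theo}\label{T1}
Assume Hypothesis \ref{hyp}. There are $c,K>0$ such that, for large $R$, the
spectral subspace of $H$ below $E_\infty+c$ consists of exactly one multiplet of
each total spin $S=|s_A-s_B|,\dots,s_A+s_B$. The energies of these multiplets
satisfy
\begin{equation}\label{Lande}
E_S(R)=\bar E(R)+\tfrac12J(R)\,S(S+1)+O\bigl(R^Ke^{-4\alpha R}\bigr),
\end{equation}
where $\bar E(R)$ and $J(R)=O(R^Ke^{-2\alpha R})$ do not depend on $S$.
\end{theo}

The second and main result gives $J(R)$ when $I_A=I_B$. This covers two copies
of any system, in any relative orientation. We denote by $\mathbf s$ the spin of
one electron and by $\mathbf S$ the total spin. The spin density of
$\psi\in\E_X$ is
$\mathbf m_\psi(x)=n_X\langle\psi(x,\cdot),\mathbf s\,\psi(x,\cdot)\rangle$,
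where $x$ is the position of the first electron and $\mathbf s$ acts on its spin.

\begin{theo}\label{T2}
Assume Hypothesis \ref{hyp} and $I_A=I_B$.
\begin{enumerate}
\item[(a)] For $X=A,B$ there is a continuous function $\lambda_X:S^2\to\R$ such
that, for all $\psi\in\E_X$ and uniformly in $\omega\in S^2$,
\[
\lim_{r\to\infty}\phi(r)^{-2}\,\mathbf m_\psi(r\omega)
=\lambda_X(\omega)\,\langle\psi,\mathbf S\psi\rangle .
\]
\item[(b)] As $R\to\infty$,
\begin{equation}\label{main}
J(R)=\bigl(\kappa(\alpha)\,\lambda_A(\ee)\,\lambda_B(-\ee)+o(1)\bigr)\,
R^{\frac7{2\alpha}-1}e^{-2\alpha R},
\end{equation}
where
\[
\kappa(\alpha)=\frac{32\pi^2}{\alpha}\Bigl(\frac4\alpha\Bigr)^{\nu}\,\Gamma(1+\nu)
\int_0^{1/2}q^{3\nu}(1-q)^{\nu}e^{-4\nu q}\,dq .
\]
\end{enumerate}
\end{theo}

\begin{rem}
For an atom, $\lambda_X$ is constant, because rotations act on $\E_X$ by
scalars. Two like atoms with $\lambda_X\ne0$ are therefore coupled
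antiferromagnetically at large distance. For $s_X=\frac12$, \eqref{main} is the
formula of \cite{SC}, with the squared amplitude of their valence orbital
replaced by $\lambda_X$. As a check, $\alpha=1$ and $\lambda_X=1/\pi$ give the
coefficient $1.636\ldots$ of \cite{HF}. For molecules, the sign of $J$ is that of
the product of the two spin densities facing each other. This is an asymptotic
form of the rule proposed by McConnell \cite{Mc}.
\end{rem}

\begin{rem}
We do not verify Hypothesis \ref{hyp} for particular many-electron systems. It
agrees with the measured spectra of, for instance, the alkali atoms, nitrogen
and chromium. We also do not prove that $\lambda_X\neq0$. If
$\lambda_A(\ee)\lambda_B(-\ee)=0$, then \eqref{main} is only an upper bound. For
$I_A\ne I_B$ we claim no more than Theorem \ref{T1}.
\end{rem}

The plan of the proof comes from Klein and Rosenberger \cite{KR}. Following
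Helffer and Sj\"ostrand \cite{HS}, they compare exact one-well eigenfunctions of
semiclassical difference operators with WKB functions. They start from an Agmon
bound which has the right exponent but loses a power of the small parameter, and
from unweighted closeness of the two functions. They then change the weight by a
logarithmic term which is monotone along the outgoing flow. This suppresses the
crude bound at the outer boundary by any desired power, and carries the good
approximation from the well through the forbidden region. We use this mechanism
with $1/R$ as the small parameter. The monotone weight appears as a barrier in
Proposition \ref{one}, and in probabilistic form in Lemma \ref{tube}.

Three features of \eqref{H} need further arguments. First, the wave functions
change sign and the electrons have no identity. We therefore measure the distance
to a well by an optimal assignment of the electrons, and estimate norms over the
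core variables by Kato's inequality, as in \cite{HH,AHHM}. Second, the minimal
paths form a one-parameter family, and the two electrons collide on each of them.
The collision is treated with a path integral, in the spirit of \cite{CS}. The
resulting WKB factor is the one found in \cite{GP,HF,SC}. Third, at the ends of
the family both electrons are on the same system and there is no WKB description.
There we use a second Agmon estimate, on a much smaller scale.

Theorem \ref{T1} is proved in Section \ref{S2} and Theorem \ref{T2} in Section
\ref{S3}. The Appendix states the known results on which we rely.

\section{Proof of Theorem \ref{T1}}\label{S2}

From now on $R$ is large, and $c,C,K$ are positive constants, independent of
$R$, which may change from line to line. We put $d(x)=\min(|x-a|,|x-b|)$ and
$\E=\E_A\otimes\E_B$. A configuration consists of positions $x_i$ and spins
$\sigma_i\in\{\up,\dn\}=\{\frac12,-\frac12\}$. Integrals over configurations
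include the sum over the spins. Since $H$ does not act on the spins, weights and
cut-offs may depend on them.

\begin{Lem}\label{ims}
For $2\le D\le R$ there are nondecreasing functions
$w_D:[0,\infty)\to[0,\alpha]$ with $\int_0^{10D}(\alpha-w_D)\le C\log D$ such
that, with $\mathcal W_D=\frac12\sum_iw_D(d(x_i))^2$, the following holds.
\begin{enumerate}
\item[(a)] $H-E_\infty-\mathcal W_R\ge-C/R$.
\item[(b)] Let $C\le D\le R^{1/2}$. Suppose that $f\in\Hi_N$ vanishes unless
$n_A+1$ electrons are within $2D$ of $a$ and the others are within $2D$ of $b$.
Then $\langle f,(H-E_\infty-\mathcal W_D)f\rangle\ge\|f\|^2/(3D)$. The same is
true with $A$ and $B$ interchanged.
\item[(c)] The spectral subspace of $H$ below $E_\infty+c$ has dimension at most
$\dim\E$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $L_*\ge4N/I$ such that $v_A(x-a)+v_B(x-b)\ge-2N/d(x)$ for $d(x)\ge L_*$.
With $c_0=\sqrt I/\pi$ let
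\[
\vartheta(s)=\min\bigl\{\tfrac\pi2,\;D^{-1}\bigl(e^{c_0(s-L_*)}-1\bigr)_+\bigr\}.
\]
This function reaches $\pi/2$ at a point $L_D\le C\log D$. Since
$\vartheta'\le c_0(\vartheta+D^{-1})$, we have
\[
\tfrac12\vartheta'^2\le\tfrac I4\sin^2\vartheta\;\mathbf 1_{\{s<L_D\}}+CD^{-2}.
\]
Put $j_0=\sin\vartheta(d)$, and let $j_A$, $j_B$ be the parts of
$\cos\vartheta(d)$ near $a$ and near $b$. For $\cc:\{1,\dots,N\}\to\{A,B,0\}$ put
$j_\cc=\prod_ij_{\cc(i)}(x_i)$, and let $k_A,k_B,k_0$ be the sizes of the three
groups. Then $\sum_\cc j_\cc^2=1$, and $j_\cc f$ is antisymmetric within each
group. By Hypothesis \ref{hyp}(b) and the definition of $I$,
\[
G^X_k:=h^X_k+(k-n_X)I-E^X_{n_X}\ge0,\qquad\text{and}\quad G^X_k\ge c\quad\text{for }k>n_X .
\]
We apply the localization formula (Proposition \ref{agmon}). On $\supp j_\cc$ we
drop the kinetic energy of group $0$, the nuclear repulsion, and all electronic
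repulsion except that inside the groups $A$ and $B$. The attraction of each of
these two groups to the distant nuclei is $O(1/R)$. This gives
\begin{equation}\label{basic}
H-E_\infty\ge\sum_\cc j_\cc\bigl(G^A_{k_A}+G^B_{k_B}\bigr)j_\cc+\sum_iV_D(x_i)
-C\bigl(D^{-2}+R^{-1}\bigr),
\end{equation}
where $V_D=j_0^2\bigl(I-2N/d-\frac I4\mathbf 1_{\{d<L_D\}}\bigr)$. We define
$w_D(s)=\bigl(\alpha-\frac{4N+2}{\alpha s}\bigr)\mathbf 1_{\{s\ge L_D\}}$. Then
$\frac12w_D(s)^2\le I-(2N+1)/s$ for $s\ge L_D$, and so
\[
V_D\ge\tfrac I4\,j_0^2,\qquad V_D\ge\tfrac12w_D(d)^2+j_0^2/d .
\]
Now (a) is immediate. In (b), a term with $k_0\ge1$ gains $1/(2D)$ from
$j_0^2/d$. A term with $k_0=0$ has $k_A=n_A+1$ and gains $c$.

For (c) we take $D=R$. A term with $k_0\ge1$ gains $I/4$. A term with $k_0=0$
and $k_A\ne n_A$ has $k_X>n_X$ for one $X$, and gains $c$. In the remaining
terms, $G^A_{n_A}+G^B_{n_B}\ge c(1-P_\cc)$, where $P_\cc$ projects onto the
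corresponding copy of $\E$. For antisymmetric $f$ the norms $\|P_\cc j_\cc f\|$
are all equal. So they all vanish on a subspace of codimension at most $\dim\E$,
and there $H\ge E_\infty+c$.
\end{proof}

Next we construct states which are localized in one well. We multiply
$\psi\in\E_X$ by a product of smooth cut-offs confining each electron to a ball
of radius $K\log R$, and restore the norm. The result $\tilde\psi$ is linear in
$\psi$ by Schur's lemma. For $K$ large,
$\|\tilde\psi-\psi\|_{H^2}\le R^{-2}\|\psi\|$ by Theorem \ref{HVZ}. Translating
to $a$ and $b$ and antisymmetrizing, we get an isometry $\T_0:\E\to\Hi_N$ which
commutes with spin rotations. Where the first $n_A$ electrons are near $a$ and
the others near $b$, it is given by
\begin{equation}\label{T0}
\T_0(\psi_A\otimes\psi_B)=\tbinom N{n_A}^{-1/2}\tilde\psi_A\otimes\tilde\psi_B .
\end{equation}
Both clusters are neutral, so $\|(H-E_\infty)\T_0\|=O(R^{-2})$. Let $\Pi$ be the
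spectral projection of $H$ below $E_\infty+c$. By Lemma \ref{ims}(c), $\Pi$ has
rank $\dim\E$, the corresponding eigenvalues are $E_\infty+O(R^{-2})$, and
$\|(1-\Pi)\T_0\|=O(R^{-2})$. We set
\[
\T=\Pi\,e^{-t_0(H-E_\infty)}\,\T_0,\qquad t_0=4\alpha R/c .
\]
Then $\T-\T_0=O(R^{-1})$ and $(H-E_\infty)(\T-\T_0)=O(R^{-2})$. Let
$\psi_{\mu_A}\otimes\psi_{\mu_B}$, $\mu=(\mu_A,\mu_B)$, be the orthonormal basis
of $\E$ in which $S_A^z=\mu_A$ and $S_B^z=\mu_B$. We denote its images under
$\T_0$ and $\T$ by $\varphi_\mu$ and $u_\mu$. Thus
\begin{equation}\label{close}
\|u_\mu-\varphi_\mu\|_{H^2}\le C/R .
\end{equation}

The function $u_\mu$ lives on configurations with $\sum_i\sigma_i=\mu_A+\mu_B$.
On these we define the distance to the well $\mu$ by
\begin{equation}\label{rho}
\rho_\mu=\min_P\Bigl(\sum_{i\in P}|x_i-a|+\sum_{i\notin P}|x_i-b|\Bigr),
\qquad |P|=n_A,\quad\sum_{i\in P}\sigma_i=\mu_A .
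\end{equation}
It is Lipschitz and invariant under permutations of the electrons. We write
\[
\delta_+(x)=|x-a|+|x-b|-R\ge0,\qquad\delta_-(x)=|x-a|-|x-b| .
\]
Suppose that $\mu_A+\mu_B=\mu_A'+\mu_B'$, and let $P,P'$ be optimal for
$\mu,\mu'$. Then
\begin{equation}\label{sum}
\rho_\mu+\rho_{\mu'}=2\sum_{i\in P\cap P'}|x_i-a|+2\sum_{i\notin P\cup P'}|x_i-b|
+\sum_{i\in P\triangle P'}\bigl(R+\delta_+(x_i)\bigr)\ge2R\,|\mu_A-\mu_A'| .
\end{equation}

\begin{prop}\label{crude}
$\bigl\|e^{\alpha\min(\rho_\mu,4R)}u_\mu\bigr\|\le R^K$.
\end{prop}

\begin{proof}
Let $f(r)=\int_0^rw_R(\min(s,|s-R|))\,ds$. Then
$\alpha r-C\log R\le f(r)\le\alpha r$ for $r\le5R$. If $r=|x-a|$ or $r=|x-b|$,
then $d(x)\ge\min(r,|r-R|)$, and hence $f'(r)\le w_R(d(x))$. Replace each
distance in \eqref{rho} by $f$ of that distance, and let $\Psi$ be the minimum of
the result and $4\alpha R$. Then $\frac12|\nabla\Psi|^2\le\mathcal W_R$ and
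$\Psi\ge\alpha\min(\rho_\mu,4R)-C\log R$. Moreover $\Psi\le C\log R$ on
$\supp\varphi_\mu$.

For $u(t)=e^{-t(H-E_\infty)}\varphi_\mu$, formula \eqref{id} and Lemma
\ref{ims}(a) give $\frac d{dt}\|e^\Psi u(t)\|^2\le\frac CR\|e^\Psi u(t)\|^2$. So
$\|e^\Psi u(t_0)\|\le R^K$. Finally
$\|e^\Psi(1-\Pi)u(t_0)\|\le e^{4\alpha R-ct_0}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The map $\T$ is a bijection from $\E$ onto the range of $\Pi$ and commutes with
spin rotations. Each spin $S$ occurs once in $\E$. This proves the first
assertion, and shows that $H\T=\T\mathsf M$, where $\mathsf M=E_S$ on the
multiplet of spin $S$.

Put $\mathsf G=\T_0^*\T=1+O(R^{-1})$ and
$\mathsf G'=(H\T_0)^*\T=\mathsf G\mathsf M$. Both operators commute with spin
rotations. So they are polynomials $\sum_jg_j\Sigma^j$ of degree at most
$2\min(s_A,s_B)$ in $\Sigma=\mathbf S_A\cdot\mathbf S_B$. On the supports of
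$\varphi_{\mu'}$ and $H\varphi_{\mu'}$ we have $\rho_{\mu'}\le C\log R$. By
\eqref{sum} and Proposition \ref{crude}, the matrix elements of $\mathsf G$ and
$\mathsf G'$ between $(s_A,-s_B)$ and $(s_A-k,k-s_B)$ are therefore
$O(R^Ke^{-2\alpha R\min(k,2)})$. The same matrix element of $\Sigma^j$ vanishes
for $j<k$ and does not vanish for $j=k$. Downward induction on $k$ gives
$g_k=O(R^Ke^{-2\alpha R\min(k,2)})$ for both operators. Consequently
\begin{equation}\label{M}
\mathsf M=\mathsf G^{-1}\mathsf G'=\mathrm{const}+J\,\Sigma+O\bigl(R^Ke^{-4\alpha R}\bigr),
\qquad J=O\bigl(R^Ke^{-2\alpha R}\bigr).
\end{equation}
Since $\mathsf M$ is self-adjoint, $J$ may be taken real. This is \eqref{Lande}.
\end{proof}

In what follows $E$ is the lowest eigenvalue of $H$, and
$\bar\rho_\mu=\min(\rho_\mu,3R/2)$.

\begin{cor}\label{point}
Both in the norm of $L^2$ and in that of $L^\infty$,
\[
(H-E)u_\mu=O\bigl(R^Ke^{-2\alpha R}\bigr),\qquad
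e^{\alpha\bar\rho_\mu}\bigl(|u_\mu|+|\nabla u_\mu|\bigr)=O(R^K).
\]
\end{cor}

\begin{proof}
By \eqref{Lande}, $(H-E)u_\mu$ is a combination of normalized eigenfunctions with
coefficients $O(R^Ke^{-2\alpha R})$. These eigenfunctions are uniformly bounded
by Proposition \ref{reg}. The second estimate now follows from Proposition
\ref{crude}, by \eqref{cacc} for $L^2$ and by Proposition \ref{reg} for
$L^\infty$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S3}

In this section $I_A=I_B=I$, and $L_0$ is a sufficiently large constant. We begin
with a single system $X$, centered at the origin, and write $n=n_X$ and
$x=r\omega$. Let $P_X$ be the projection onto the ground states of $h^X_{n-1}$.
Singling out the first electron, we have
\[
h^X_n-E^X_n=-\tfrac12\Delta_x+I-\frac1r+\K_X(x),\qquad
\K_X(x)=h^X_{n-1}-E^X_{n-1}+v_X(x)+\frac1r+\sum_{j=1}^{n-1}\frac1{|x-y_j|}\,.
\]

\begin{Lem}\label{fibre}
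For $r\ge L_0$ we have $\|\K_X(x)P_X\|\le Cr^{-2}$ and
$P_X^\perp\K_X(x)P_X^\perp\ge cP_X^\perp$. In particular $\K_X(x)\ge-C_*r^{-2}$
for some $C_*>0$.
\end{Lem}

\begin{proof}
The last three terms of $\K_X(x)$ add up to
$\sum_j(|x-y_j|^{-1}-r^{-1})+O(r^{-2})$. This is at least $-C/r$, so the second
claim follows from the spectral gap of $h^X_{n-1}$. For $|y_j|\le r/2$ the $j$-th
term is $O(|y_j|r^{-2})$. On the range of $P_X$, the region $|y_j|>r/2$
contributes $O(e^{-cr})$, by Hardy's inequality and exponential decay.
\end{proof}

We introduce
\[
\Lo=\tfrac12\Delta+\nabla\log\phi\cdot\nabla
=\tfrac12\partial_r^2+\Bigl(\frac{2\nu}r-\alpha\Bigr)\partial_r+\frac1{2r^2}\Delta_{S^2},
\qquad \Po=-\tfrac12\Delta+I-\frac1r-\frac{C_*}{r^2}\,.
\]
A direct computation shows that
\begin{equation}\label{conj}
\Bigl(-\tfrac12\Delta+I-\frac1r\Bigr)(\phi f)=-\phi\Bigl(\Lo f+\frac{\nu(2\nu-1)}{r^2}f\Bigr).
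\end{equation}
For any given $C'>0$, if $L_0$ is large and $r\ge L_0$,
\begin{equation}\label{lyap}
\Lo r\le-\frac\alpha2,\qquad \Lo e^{-C'/r}\le-\frac{\alpha C'}{2r^2}\,e^{-C'/r}.
\end{equation}
Hence, for $C'$ large, $\tilde\phi=\phi e^{-C'/r}$ satisfies $\Po\tilde\phi\ge0$
on $\{r\ge L_0\}$.

For $\psi\in\E_X$ we put $F_\psi(x)=\sqrt n\,\psi(x,\cdot)\in\C^2\otimes\Hi_{n-1}$.
The next statement is close to results in \cite{LS,AHHM}. We prove it in the form
we need.

\begin{prop}\label{amp}
The limit $\mathcal A_X(\omega)\psi=\lim_{r\to\infty}F_\psi(r\omega)/\phi(r)$
exists, uniformly in $\omega$. It is continuous in $\omega$ and lies in the range
of $P_X$.
\end{prop}

\begin{proof}
Write $F=F_\psi$. By Kato's inequality (Proposition \ref{kato}) and Lemma
\ref{fibre}, $\Po\|F\|\le0$ for $r>L_0$. The maximum principle gives
$\|F\|\le C\phi$. In the same way,
\[
\bigl(-\tfrac12\Delta+I-\tfrac1r+c\bigr)\|P_X^\perp F\|\le C\phi\,r^{-2},
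\]
and comparison with a multiple of $\phi\,r^{-2}$ gives
$\|P_X^\perp F\|\le C\phi\,r^{-2}$.

It remains to treat a real component $G$ of the bounded function $P_XF/\phi$,
which has finitely many components. By \eqref{conj} and Lemma \ref{fibre},
$\Lo G=O(r^{-2})$. Each coefficient $g(r)$ of $G$ in spherical harmonics is
bounded and satisfies $\frac12g''+(2\nu/r-\alpha)g'=O(r^{-2})$. Integrating this
from infinity we get $g'=O(r^{-2})$, so $g$ has a limit.

Now let $O$ be a rotation. Since $\Lo$ is rotation invariant, the maximum
principle with the barrier $C(L^{-1}-r^{-1})+\ep r$, $\ep\downarrow0$, gives
\[
\sup_{r\ge L}|G\circ O-G|\le\sup_{r=L}|G\circ O-G|+C/L\qquad(L\ge L_0).
\]
So the functions $G(r\,\cdot)$ are equicontinuous on $S^2$. Since their
coefficients converge, they converge uniformly.
\end{proof}

The map $\mathcal A_X(\omega)$ commutes with spin rotations, and $\E_X$ is
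irreducible. By the Wigner--Eckart theorem,
\begin{equation}\label{WE}
\mathcal A_X(\omega)^*\,\mathbf s\,\mathcal A_X(\omega)=\lambda_X(\omega)\,\mathbf S
\quad\text{on }\E_X
\end{equation}
with a real continuous function $\lambda_X$. This proves Theorem \ref{T2}(a).

We return to $H$ and put
\[
\ell=\log^2R,\qquad\Lambda=\ell^2 .
\]
Note that $e^{-c\ell}=O(R^{-\infty})$. We call the first $n_A$ electrons the
$A$-group and the others the $B$-group. We rename the first member of each group
$(x_1,\sigma_1)$ and $(x_2,\sigma_2)$, call the remaining electrons the cores,
and set $r_1=|x_1-a|$, $r_2=|x_2-b|$. Let $\zeta$ be a smooth cut-off with
bounded derivatives, equal to $1$ for $|y|\le\ell$ and to $0$ for $|y|\ge2\ell$.
Let $\Xi$ be the product of the functions $\zeta(y-a)$ over the $A$-core, the
functions $\zeta(y-b)$ over the $B$-core, and the indicator that the spins of the
$A$-group add up to $\mu_A$. We shall compare
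\[
U_\mu(x_1,x_2)=\Bigl(\frac{N!}{(n_A-1)!\,(n_B-1)!}\Bigr)^{1/2}\,\Xi\,u_\mu
\quad\text{with}\quad
F_\mu(x_1,x_2)=F_{\psi_{\mu_A}}(x_1-a)\otimes F_{\psi_{\mu_B}}(x_2-b).
\]
Both take values in $\C^2\otimes\Hi_{n_A-1}\otimes\C^2\otimes\Hi_{n_B-1}$, the
$B$-core being translated back to the origin. We write $U^\sigma_\mu$ for the
component with $\sigma_1=\sigma$ and $\sigma_2=-\sigma$. As a differential
expression,
\begin{equation}\label{split}
H-E=-\tfrac12\Delta_{x_1}-\tfrac12\Delta_{x_2}+2I-\frac1{r_1}-\frac1{r_2}
+\K_A(x_1-a)+\K_B(x_2-b)+V_{AB},
\end{equation}
where $V_{AB}$ is the interaction between the two clusters plus $E_\infty-E$. Let
$m=R-\max(r_1,r_2)\ge\ell^2/2$. Then, on $\supp\Xi$,
\begin{equation}\label{W}
V_{AB}=W+O(\ell m^{-2}),\qquad
W=\frac1{|x_1-x_2|}+\frac1R-\frac1{|x_1-b|}-\frac1{|x_2-a|}\,.
\end{equation}
If in addition $\min(r_1,r_2)\le2\ell$, then $V_{AB}=O(\ell m^{-2})$.

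Suppose that $m\ge2\ell$ and $r_1+r_2\le5R/4$, and that either
$\sigma_1\ne\sigma_2$ or $\min(r_1,r_2)\le2\ell$. Then on $\supp\Xi$ the
$A$-group is an optimal set $P$ in \eqref{rho}. Indeed, any other admissible set
is obtained by exchanging pairs $i\in P$, $j\notin P$ of equal spin. Such an
exchange changes the cost by $\delta_-(x_j)-\delta_-(x_i)$. This is nonnegative,
because $\delta_-\le4\ell-R$ within $2\ell$ of $a$, $\delta_-\ge R-4\ell$ within
$2\ell$ of $b$, $\delta_-(x_1)\le R-4\ell$ and $\delta_-(x_2)\ge4\ell-R$. For
such points and spins, Corollary \ref{point} therefore gives
\begin{equation}\label{apriori}
\|U_\mu\|\le R^Ke^{-\alpha(r_1+r_2)},\qquad
\|(H-E)U_\mu\|\le R^Ke^{-\alpha\ell}e^{-\alpha(r_1+r_2)} .
\end{equation}
Here we used that $[H,\Xi]$ is supported where a core electron has $d\ge\ell$.
The same bounds hold for $\zeta(x_1-a)U_\mu$.

We first consider the case that only one electron is far from its center.

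\begin{prop}\label{one}
For $L_0\le r_2\le R-\ell^2$,
\begin{equation}\label{one1}
\bigl\|\zeta(\cdot-a)U_\mu(\cdot,x_2)-F_\mu(\cdot,x_2)\bigr\|_{L^2(dx_1)}
\le\frac{C\ell}{R-r_2}\,\phi(r_2).
\end{equation}
For each fixed $L\ge L_0+1$, if $r_1=L$ and $L\le r_2\le R-2\ell^2$, then
\begin{equation}\label{one2}
\|U_\mu-F_\mu\|\le\frac{C_L\,\ell}{R-r_2}\,\phi(r_1)\phi(r_2).
\end{equation}
The same statements hold with the two groups interchanged.
\end{prop}

\begin{proof}
Write $r=r_2$ and $r_*=R-\ell^2/2$, and let $f(x_2)$ be the left side of
\eqref{one1}. The function inside the norm is antisymmetric in the whole
$A$-group, and $h^A_{n_A}-E^A_{n_A}\ge0$ on such functions. Moreover $F_\mu$ is
annihilated by the right side of \eqref{split} without $V_{AB}$. So Kato's
inequality, \eqref{W} and \eqref{apriori} give
\[
\Po f\le\frac{C\ell}{(R-r)^2}\,(f+\phi)\qquad(L_0<r<r_*).
\]
At $r=L_0$ we have $f\le C/R$, by \eqref{T0}, \eqref{close} and the Sobolev
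inequality in $x_2$. At $r=r_*$ we only know that $f\le R^K\tilde\phi$. We use
the increasing weight
\[
\beta(r)=\frac{C_1\ell}{R-r}+R^Ke^{\alpha(r-r_*)/2}.
\]
Since $\Po\tilde\phi\ge0$ and $r^{-1}+\tilde\phi'/\tilde\phi\le-\alpha/2$, we
have, for $C_1$ large,
\[
\Po(\tilde\phi\beta)\ge\tfrac12\tilde\phi\,(\alpha\beta'-\beta'')
\ge\frac{C\ell}{(R-r)^2}\,(\tilde\phi\beta+\phi).
\]
The zero order coefficient of $\Po-C\ell(R-r)^{-2}$ is positive, so the maximum
principle gives $f\le\tilde\phi\beta$. For $r\le R-\ell^2$ the second term of
$\beta$ is $O(R^{-\infty})$. This proves \eqref{one1}.

For \eqref{one2}, consider the unit ball in $\R^6$ around $(x_1,x_2)$. There
Kato's inequality gives
$(-\Delta-C)\|U_\mu-F_\mu\|\le C_L\ell(R-r_2)^{-2}\phi(r_2)$. The $L^2$ norm of
$\|U_\mu-F_\mu\|$ on this ball is bounded by \eqref{one1}. The local bound for
subsolutions \cite[Theorem 8.17]{GT} concludes the proof.
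\end{proof}

We now let both electrons leave. We work in the set
\[
\mathcal D=\bigl\{(x_1,x_2):\ r_1,r_2\ge L_0+1,\quad r_1+r_2\le R+\ell^3,\quad m\ge\ell^7\bigr\}.
\]
Fix $L\ge L_0+1$ and a point of $\mathcal D$ with $r_1,r_2\ge L$. Write
$x_1-a=r_1\omega_1$ and $x_2-b=r_2\omega_2$. Let $r_i(t)\omega_i(t)$, $i=1,2$, be
independent diffusions with generator $\Lo$ starting at $r_i\omega_i$, and let
$x_i(t)$ be the corresponding positions. Let $\tau_0$ be the first time at which
$\min_ir_i(t)=L$. Let $\tau$ be the minimum of $\tau_0$ and the first time at
which, for some $i$,
\begin{equation}\label{tubedef}
|r_i(t)-r_i+\alpha t|+\bigl|r_i(t)\omega_i(t)-(r_i-\alpha t)_+\omega_i\bigr|=\Lambda\sqrt{1+t}.
\end{equation}
Since $\min_ir_i\le m+\ell^3$, this definition implies
\begin{equation}\label{det}
\tau\le Cm,\qquad\text{and}\quad r_i(t)\le r_i+C\Lambda^2\le R-m/2\quad\text{for }t\le\tau .
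\end{equation}

\begin{Lem}\label{tube}
We have $\Prb(\tau<\tau_0)=O(R^{-\infty})$ and
$\Ex|\omega_i(\tau)-\omega_i|^2\le C/L$. For any given $C_1$, if $L_0$ is large,
\[
\Ex\exp\Bigl(C_1\int_0^\tau\bigl(r_1(t)^{-2}+r_2(t)^{-2}\bigr)dt\Bigr)\le e^{C/L}.
\]
\end{Lem}

\begin{proof}
By \eqref{lyap} with $C'=2C_1/\alpha$, the process
$\exp\sum_i\bigl(-C'/r_i(t)+C_1\int_0^tr_i(s)^{-2}ds\bigr)$ is a supermartingale
up to $\tau_0$. This gives the last claim. The second follows from it, because
$\Lo(\omega\cdot\omega_i)=-r^{-2}\,\omega\cdot\omega_i$.

For the first claim we drop the index $i$. By \eqref{lyap},
$r(t)\exp\bigl(\frac\alpha2\int_0^tr(s)^{-1}ds\bigr)$ is a supermartingale. So
$\int_0^\tau r(s)^{-1}ds\le\ell$, except with probability $Re^{-\alpha\ell/2}$.
Put $Z_t=r(t)\omega(t)-(r-\alpha t)_+\omega$. Its drift is
\[
-\alpha\bigl(\omega(t)-\mathbf 1_{\{\alpha t<r\}}\omega\bigr)+(2\nu-1)\,\omega(t)/r(t),
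\]
and the first term has a nonpositive scalar product with $Z_t$. It\^o's formula,
applied to $r(t)$ and to $(1+t+|Z_t|^2)^{1/2}$, gives
\[
|r(t)-r+\alpha t|+|Z_t|\le5\sqrt{1+t}+C\int_0^tr(s)^{-1}ds+|M_t|+|M_t'|,
\]
where $M,M'$ are martingales with quadratic variation at most $t$. We apply the
exponential martingale inequality on dyadic time intervals. It shows that
$|M_t|+|M_t'|\le\ell\sqrt{1+t}$ for all $t\le\tau$, except with probability
$O(R^{-\infty})$. Since $C\ell<\Lambda$, \eqref{tubedef} then does not occur.
\end{proof}

Write $x_i=\xi_i+z_i\ee$ with $\xi_i\perp\ee$, and let $p=|\xi_1-\xi_2|$ and
$q=m/R$. The region in which the electrons pass each other is
\[
\mathcal M=\bigl\{(x_1,x_2):\ m\ge\ell^7,\quad|\xi_1|,|\xi_2|\le\ell\sqrt m,\quad|z_1-z_2|\le\ell^2\bigr\}.
\]
On $\mathcal M$ the numbers $m$, $\min(r_1,r_2)$ and $\min(z_1,R-z_1)$ agree up to
$O(\ell^2)$, and $\mathcal M\subset\mathcal D$. We define the WKB function
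\begin{equation}\label{wkb}
g=\phi(r_1)\phi(r_2)\,\chi,\qquad
\chi=\Bigl(\frac{p+\Lambda^2}m\Bigr)^{\nu}\frac{e^{-2\nu q}}{(1-q)^{2\nu}},
\end{equation}
and the constant vector
$\av^\sigma_\mu=(\mathcal A_A(\ee)\psi_{\mu_A})_\sigma\otimes(\mathcal A_B(-\ee)\psi_{\mu_B})_{-\sigma}$.
The subscripts $\pm\sigma$ select the spin of the outer electron.

\begin{prop}\label{two}
\begin{enumerate}
\item[(a)] $\|U^\sigma_\mu\|\le C\phi(r_1)\phi(r_2)$ on $\mathcal D$.
\item[(b)] $\|U^\sigma_\mu\|\le Cg$ on $\mathcal M$.
\item[(c)] For each $\ep>0$, $U^\sigma_\mu/g\to\av^\sigma_\mu$ as $R\to\infty$,
uniformly on the part of $\mathcal M$ where $m\ge\ep R$ and $p\ge\ep\sqrt R$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal U=U^\sigma_\mu/(\phi(r_1)\phi(r_2))$ and $\av=\av^\sigma_\mu$. In
this proof $m$, $p$, $q$ and $\chi$ refer to the starting point of the diffusion.
Let $\bar W$ be $W$ with $|x_1-x_2|^{-1}$ replaced by $\min(1,|x_1-x_2|^{-1})$,
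and put $\gamma=C(r_1^{-2}+r_2^{-2}+\ell m^{-2})$. We combine \eqref{conj},
\eqref{split}, \eqref{W} and \eqref{apriori} with Lemma \ref{fibre} and Kato's
inequality. In a neighborhood of the region visited up to time $\tau$, we obtain
\begin{align}
(\Lo_1+\Lo_2-\bar W)\|\mathcal U\|&\ge-\gamma\|\mathcal U\|-O(R^{-\infty}),\label{sub}\\
\bigl|(\Lo_1+\Lo_2-W)\langle\av,\mathcal U\rangle\bigr|
&\le\|\av\|\,\bigl(\gamma\|\mathcal U\|+O(R^{-\infty})\bigr).\label{proj}
\end{align}
For \eqref{proj} we used that $\av$ lies in the range of $P_A\otimes P_B$. Along
the diffusion, set
\[
Y_t=e^{-\int_0^t\bar W}\,\mathcal U(x_1(t),x_2(t)),\qquad
\Theta_t=\int_0^t\gamma,\qquad N_t=\|Y_t\|+R^{-\nu-1}.
\]
By \eqref{det}, $\int_0^t\bar W\ge-C$ for $t\le\tau$. Since $\gamma\ge R^{-2}$,
\eqref{sub} and Proposition \ref{dynkin} show that $e^{\Theta_t}N_t$ is a
submartingale up to $\tau$. Thus
\begin{equation}\label{up}
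\|Y_0\|\le\Ex\bigl[e^{\Theta_\tau}N_\tau\bigr],\qquad\text{and}\qquad
\Ex\,e^{2\Theta_\tau}\le e^{C/L+C\ell/m}
\end{equation}
by Lemma \ref{tube}. We always have $\|Y_\tau\|\le R^K$, by \eqref{apriori}. So
the event $\{\tau<\tau_0\}$ contributes $O(R^{-\infty})$ to all expectations
below. On $\{\tau=\tau_0\}$, \eqref{one2} and Proposition \ref{amp} give
\begin{equation}\label{bdry}
\bigl\|\mathcal U(x(\tau))-(\mathcal A_A(\omega_1(\tau))\psi_{\mu_A})_\sigma\otimes
(\mathcal A_B(\omega_2(\tau))\psi_{\mu_B})_{-\sigma}\bigr\|\le\ep_L+C_L\ell/m .
\end{equation}
Here and below, $\ep_L$ denotes numbers, independent of $R$, which tend to $0$ as
$L\to\infty$. With $L=L_0+1$, \eqref{up} and \eqref{bdry} prove (a).

Now let the starting point lie in $\mathcal M$. Then
$\omega_1=\ee+O(\ell/\sqrt m)$ and $\omega_2=-\ee+O(\ell/\sqrt m)$. By
\eqref{tubedef}, for $t\le\tau$,
\begin{gather*}
x_2(t)-x_1(t)=\xi_2-\xi_1+2\alpha t\,\ee+O\bigl(\Lambda\sqrt{1+t}\bigr),\\
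x_1(t)=(z_1-\alpha t)\ee+O(\Lambda\sqrt m),\qquad
x_2(t)=(z_1+\alpha t)\ee+O(\Lambda\sqrt m).
\end{gather*}
On $\{\tau=\tau_0\}$ we also have $\alpha\tau=m+O(\Lambda\sqrt m)$. On this event,
the integral of the last three terms of $W$ is therefore
\begin{equation}\label{attr}
\int_0^{m/\alpha}\Bigl(\frac1R-\frac1{m+\alpha t}-\frac1{R-m+\alpha t}\Bigr)dt+o(1)
=2\nu\Bigl(q+\log\frac{1-q}2\Bigr)+o(1).
\end{equation}
With $y=p+\Lambda^2+2\alpha t$, the first term of $\bar W$ is at least
$y^{-1}-C\Lambda y^{-3/2}$. Its integral is thus at least
$\nu\log(m/(p+\Lambda^2))-C$. Hence $e^{-\int_0^\tau\bar W}\le C\chi$ on
$\{\tau=\tau_0\}$. Since $\chi\ge cR^{-\nu}$, (b) follows from \eqref{up} and
\eqref{bdry}.

In case (c), put $p_t=(p^2+4\alpha^2t^2)^{1/2}$. Then
$|x_1(t)-x_2(t)|=p_t+O(\Lambda\sqrt{p_t})$, so $\bar W=W$ along the path. On
$\{\tau=\tau_0\}$,
\[
\int_0^\tau\frac{dt}{|x_1(t)-x_2(t)|}=\int_0^\tau\frac{dt}{p_t}+O\bigl(\Lambda p^{-1/2}\bigr)
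=\nu\log\frac{4m}p+o(1).
\]
Together with \eqref{attr}, this gives $e^{-\int_0^\tau W}=(1+o(1))\chi$. By
\eqref{bdry}, Lemma \ref{tube} and the continuity of $\mathcal A_X$,
\[
\Ex\|Y_\tau/\chi-\av\|^2+\Ex\bigl(e^{\Theta_\tau}-1\bigr)^2\le\ep_L+o(1).
\]
So \eqref{up} yields $\|Y_0\|/\chi\le\|\av\|+\ep_L+o(1)$. Next, by \eqref{proj}
and the submartingale property,
\[
\bigl|\langle\av,Y_0\rangle-\Ex\langle\av,Y_\tau\rangle\bigr|
\le C\,\Ex\int_0^\tau\gamma N_t\,dt
\le C\,\Ex\bigl[(e^{\Theta_\tau}-1)N_\tau\bigr]\le(\ep_L+o(1))\,\chi .
\]
Hence $\re\langle\av,Y_0\rangle/\chi\ge\|\av\|^2-\ep_L-o(1)$. Expanding the
square, we get $\|Y_0/\chi-\av\|^2\le\ep_L+o(1)$. The left side does not depend
on $L$, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
We fix $\mu=(s_A,-s_B)$ and $\mu'=(s_A-1,1-s_B)$, and write $u=u_\mu$ and
$u'=u_{\mu'}$.

\smallskip
{\sl Step 1: The flux formula.}\\
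Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to
$1$ on $[1,\infty)$. Put $\eta=\theta(\rho_\mu-\rho_{\mu'})$. By Green's formula,
\[
\mathcal F:=\frac12\int\nabla\eta\cdot\bigl(\bar u'\nabla u-u\nabla\bar u'\bigr)
=\langle\eta u',(H-E)u\rangle-\langle(H-E)u',\eta u\rangle .
\]
By \eqref{sum}, $\rho_\mu\ge R-1$ on $\supp\eta$, and $\rho_{\mu'}\ge R-1$ on
$\supp(1-\eta)$. So Corollary \ref{point} gives
$\mathcal F=\langle u',(H-E)u\rangle+O(R^Ke^{-3\alpha R})$. We insert
$(H-E)u=\sum_{\tilde\mu}(\mathsf M-E)_{\tilde\mu\mu}u_{\tilde\mu}$. Here
$\|u'\|=1+O(R^{-1})$. For $\tilde\mu\ne\mu'$ we have
$\langle u',u_{\tilde\mu}\rangle=O(R^Ke^{-2\alpha R})$, by \eqref{sum} and
Proposition \ref{crude}. With \eqref{M} we obtain
\begin{equation}\label{flux}
\mathcal F=\tfrac12J\,(S_A^-S_B^+)_{\mu'\mu}\,\bigl(1+O(R^{-1})\bigr)+O\bigl(R^Ke^{-3\alpha R}\bigr),
\end{equation}
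where $(S_A^-S_B^+)_{\mu'\mu}\ne0$.

\smallskip
{\sl Step 2: Localization of the flux.}\\
On $\supp\nabla\eta$ we have $|\rho_\mu-\rho_{\mu'}|\le1$. By Corollary
\ref{point}, the part where $\rho_\mu+\rho_{\mu'}>2R+\ell$ contributes
$O(R^{-\infty})e^{-2\alpha R}$ to $\mathcal F$, even in absolute value.

On the remaining part, \eqref{sum} forces $|P\triangle P'|=2$. After relabelling,
$P\setminus P'$ consists of an electron $x_1$ of spin $\up$, and $P'\setminus P$
of an electron $x_2$ of spin $\dn$. The cores are within $\ell/2$ of their
centers, and
\begin{equation}\label{zone}
\delta_+(x_1)+\delta_+(x_2)\le\ell,\qquad|\delta_-(x_1)-\delta_-(x_2)|\le1 .
\end{equation}
This implies $|z_1-z_2|\le C\ell$ and
$|\xi_i|^2\le2\ell\min(|z_i|,|R-z_i|)+\ell^2$. We call the parts $z_1\le\ell^8$
and $z_1\ge R-\ell^8$ the end zones, and the rest the bulk.

\smallskip
{\sl Step 3: The end zones.}\\
We show that these contribute at most $\ell^C\phi(R)^2$, which is
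$o(R^{7\nu-1}e^{-2\alpha R})$. By symmetry it is enough to treat the zone near
$a$. Let $D=32\ell^8$. Let $\Omega$ be the set of configurations in which $n_A+1$
electrons, with spins adding up to $\mu_A-\frac12$, are within $2D$ of $a$, and
the others are within $2D$ of $b$. Let $\Xi_D$ be a symmetric cut-off with bounded
gradient, supported in $\Omega$, and equal to $1$ at the points of $\Omega$ where
all $d(x_i)\le D$.

Among the electrons near $a$, let $x_1$ now denote the outermost one with spin
$\up$ and $x_2$ the outermost one with spin $\dn$. Put $r_\up=|x_1-a|$ and
$r_\dn=|x_2-a|$. With $f(r)=\int_0^rw_D$ we define
\[
\Psi=f(\min(r_\up,D/8))-f(r_\dn),\qquad\Psi'=f(\min(r_\dn,D/8))-f(r_\up).
\]
In the end zone, $\Xi_D=1$ and $\Psi+\Psi'=0$. By the Cauchy--Schwarz inequality,
it suffices to prove
\begin{equation}\label{end}
\|e^\Psi\Xi_Du\|_{H^1}\le D^C\phi(R),
\end{equation}
and the same bound for $u'$ and $\Psi'$. The proof of the latter is identical,
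with $\up$ and $\dn$ interchanged.

We have $\frac12|\nabla\Psi|^2\le\mathcal W_D$. Lemma \ref{ims}(b), \eqref{id},
\eqref{cacc} and Corollary \ref{point} give
\[
\|e^\Psi\Xi_Du\|_{H^1}\le D^C\|e^\Psi u\|_{L^2(\supp\nabla\Xi_D)}+e^{-3\alpha R/2}.
\]
On $\Omega$, an optimal set in \eqref{rho} consists of all electrons near $a$
except one electron $x_j$ of spin $\dn$. Thus
\[
\rho_\mu=\min_j\Bigl(|x_j-b|+\sum_{i\ne j}d(x_i)\Bigr)\ge R-r_\dn+r_\up+\sum_{i\ne1,2}d(x_i),
\]
while $\Psi\le\alpha\min(r_\up,D/8)-\alpha r_\dn+C\log D$. It follows that
\begin{equation}\label{gain}
\Psi\le\alpha\rho_\mu-\alpha R-\alpha\ell+C\log D
\end{equation}
if $r_\up\ge D/4$, or if $d(x_i)\ge\ell$ for some $i\ne1,2$. At all other points
of $\supp\nabla\Xi_D$ we have $r_\dn\ge D$. If at such a point $|x_2-b|>R-D/2$,
then $\rho_\mu\ge R-r_\dn+r_\up+D/2$, and \eqref{gain} holds again. By Corollary
\ref{point}, the set where \eqref{gain} holds contributes
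$O(R^{-\infty})e^{-\alpha R}$.

On what is left, we take $x_2$ together with the electrons near $b$ as the
$B$-group. Then $\Xi=1$, $r_1=r_\up\le D/4$ and $R-r_\dn\le r_2\le R-D/2$. We use
Proposition \ref{two}(a) for $r_1\ge L_0+1$, and \eqref{one1} for
$r_1\le L_0+1$. We have $e^{f(r_1)}\phi(r_1)\le D^C$ for $r_1\ge L_0+1$, and
$e^{-f(r_\dn)}\phi(r_2)\le D^C\phi(R)$. Since $(x_1,x_2)$ ranges over a volume
$O(D^6)$, \eqref{end} follows.

\smallskip
{\sl Step 4: The bulk.}\\
We tile $\R^6$ by unit cubes $\mathcal C$ and keep those which meet the set given
by \eqref{zone} and $\ell^8\le z_1\le R-\ell^8$. The doubled cubes lie in
$\mathcal M$, and so do their images under $x_1\leftrightarrow x_2$. Put
\[
U=U^\up_\mu(x_1,x_2),\quad U'=U^\dn_{\mu'}(x_2,x_1),\quad g'=g(x_2,x_1),\quad
\av=\av^\up_\mu,\quad\av'=\av^\dn_{\mu'} .
\]
The square of the constant in the definition of $U_\mu$ is the number of ways to
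choose $x_1$, $x_2$ and the two cores among the $N$ electrons. Transposing the two
outer electrons in $u'$ produces a minus sign. On the cubes and on $\supp\Xi$ we
have $\eta=\theta(\delta_-(x_1)-\delta_-(x_2))$, by the optimality statement
preceding \eqref{apriori}. Therefore Steps 2 and 3 give
\[
\mathcal F=\sum_{\mathcal C}\mathcal F_{\mathcal C}+o\bigl(R^{7\nu-1}e^{-2\alpha R}\bigr),\qquad
\mathcal F_{\mathcal C}=-\frac12\int_{\mathcal C}\nabla\eta\cdot
\bigl(\langle U',\nabla U\rangle-\langle\nabla U',U\rangle\bigr)\,dx_1dx_2 .
\]
On a doubled cube, $g$ and $g'$ are constant multiples of $e^{-\alpha(z_1-z_2)}$
and $e^{\alpha(z_1-z_2)}$, up to factors $1+o(1)$. Also
$\nabla\delta_-=2\ee+o(1)$ there. By Proposition \ref{two}(b), \eqref{apriori} and
\eqref{cacc}, we have $\|U\|_{H^1(\mathcal C)}\le C\|g\|_{L^2(\mathcal C)}$, and
likewise for $U'$. Hence
\begin{equation}\label{dom}
|\mathcal F_{\mathcal C}|\le C\int_{\mathcal C}gg' .
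\end{equation}

Consider any sequence of cubes, with $R\to\infty$, on which $m\ge\ep R$ and
$p\ge\ep\sqrt R$. Translate them to a fixed cube, and divide $U$ and $U'$ by the
values of $g$ and $g'$ at the center. By Proposition \ref{two}(c), the quotients
converge in $L^2$ to $e^{-\alpha(z_1-z_2)}\av$ and $e^{\alpha(z_1-z_2)}\av'$.
Being bounded in $H^1$, they converge weakly in $H^1$. Along a subsequence
$\nabla\eta$ converges uniformly. So we may pass to the limit in
$\mathcal F_{\mathcal C}$, and we find, uniformly for such cubes,
\begin{equation}\label{sharp}
\mathcal F_{\mathcal C}=4\alpha\,\langle\av',\av\rangle
\int_{\mathcal C}\theta'\bigl(\delta_-(x_1)-\delta_-(x_2)\bigr)\,gg'+o(1)\int_{\mathcal C}gg' .
\end{equation}

It remains to integrate. Let $z=z_1$ and $s=z(R-z)/R$. On all the cubes,
$\delta_+(x_i)=|\xi_i|^2/(2s)+o(1)$, and so
\[
gg'=(1+o(1))\,\bigl(z(R-z)\bigr)^{4\nu-2}e^{-2\alpha R}\,
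e^{-\alpha(|\xi_1|^2+|\xi_2|^2)/(2s)}\,\chi^2,\qquad
\chi^2\le C\Bigl(\frac{p+\sqrt m}m\Bigr)^{2\nu}.
\]
On the cubes, $z_2$ ranges over an interval of bounded length when the other
variables are fixed. The integral of $gg'$ over $\xi_1,\xi_2,z_2$ is thus at most
$CR^{4\nu-2}m^{3\nu}e^{-2\alpha R}$. By \eqref{dom} and scaling, the cubes
excluded from \eqref{sharp} contribute a fraction of $R^{7\nu-1}e^{-2\alpha R}$
which tends to $0$ with $\ep$.

In \eqref{sharp}, the integration of $\theta'$ over $z_2$ gives $\frac12+o(1)$.
Moreover,
\[
\int_{\R^4}e^{-\alpha(|\xi_1|^2+|\xi_2|^2)/(2s)}\,|\xi_1-\xi_2|^{2\nu}\,d\xi_1d\xi_2
=\Bigl(\frac{2\pi s}\alpha\Bigr)^2\Bigl(\frac{4s}\alpha\Bigr)^\nu\Gamma(1+\nu).
\]
The halves $z\le R/2$ and $z\ge R/2$ contribute equally, and on each of them
$s=Rq(1-q)(1+o(1))$. Letting first $R\to\infty$ and then $\ep\to0$, we get
\[
\frac{\mathcal F}{R^{7\nu-1}e^{-2\alpha R}}\longrightarrow
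\langle\av',\av\rangle\,\frac{16\pi^2}\alpha\Bigl(\frac4\alpha\Bigr)^\nu\Gamma(1+\nu)
\int_0^{1/2}q^{3\nu}(1-q)^\nu e^{-4\nu q}\,dq
=\tfrac12\kappa(\alpha)\,\langle\av',\av\rangle .
\]
Finally, by \eqref{WE},
\begin{align*}
\langle\av',\av\rangle
&=\bigl\langle\mathcal A_A(\ee)\psi_{\mu_A'},\,s^-\mathcal A_A(\ee)\psi_{\mu_A}\bigr\rangle\,
\bigl\langle\mathcal A_B(-\ee)\psi_{\mu_B'},\,s^+\mathcal A_B(-\ee)\psi_{\mu_B}\bigr\rangle\\
&=\lambda_A(\ee)\,\lambda_B(-\ee)\,(S_A^-S_B^+)_{\mu'\mu}.
\end{align*}
Comparison with \eqref{flux} gives \eqref{main}.
\end{proof}

\appendix

\section{Earlier results}

For convenience we state the standard facts used above. The first combines the
HVZ theorem, Zhislin's theorem and the exponential decay of bound states; see
\cite{HuS}.

\begin{theo}\label{HVZ}
For $1\le k\le n_X$, $E^X_k$ is an isolated eigenvalue of $h^X_k$ of finite
multiplicity, and $E^X_k<E^X_{k-1}$. Its eigenfunctions and their derivatives up
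to second order are in $L^2$ with a weight $e^{c|x|}$ for some $c>0$.
\end{theo}

The next identities follow by integration by parts; see \cite{Ag,HuS}.

\begin{prop}\label{agmon}
Let $\beta\ge0$ be bounded and Lipschitz, and let $f\in H^2$. Then
\begin{equation}\label{id}
\langle\beta f,(H-E)\beta f\rangle=\re\langle\beta^2f,(H-E)f\rangle
+\tfrac12\bigl\||\nabla\beta|f\bigr\|^2 .
\end{equation}
In particular, $H=\sum_\cc j_\cc Hj_\cc-\frac12\sum_\cc|\nabla j_\cc|^2$ as forms
if $\sum_\cc j_\cc^2=1$. Since $H+C\ge-\frac14\Delta$ uniformly in $R$, also
\begin{equation}\label{cacc}
\|\beta\nabla f\|\le C\bigl\|(\beta+|\nabla\beta|)f\bigr\|+C\|\beta(H-E)f\| .
\end{equation}
\end{prop}

\begin{prop}\label{reg}
Let $f\in H^2$, let $E'$ lie in a fixed bounded set, and let $Q$ be the unit ball
around $x\in\R^{3N}$. Then, with $C$ independent of $x$ and $R$,
\[
|f(x)|+|\nabla f(x)|\le C\|f\|_{L^2(Q)}+C\|(H-E')f\|_{L^\infty(Q)}\qquad\text{for a.e. }x .
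\]
\end{prop}

This is obtained as in \cite{HHS}. Let $\Phi$ be $\frac12\sum_{i<j}|x_i-x_j|$
minus the sum of all electron--nucleus distances, weighted by the nuclear
charges. Then $\frac12\Delta\Phi$ is the electronic Coulomb potential, and
$\nabla\Phi$ is uniformly bounded. So $e^{\Phi(x)-\Phi}f$ solves an elliptic
equation with uniformly bounded coefficients, and \cite[Theorems 8.17 and
8.32]{GT} apply.

The following is Kato's inequality \cite{Ka} for functions with values in a
Hilbert space. As in the scalar case, it follows by differentiating
$(\|F\|^2+\ep)^{1/2}$.

\begin{prop}\label{kato}
Let $F\in H^2_{\rm loc}$ satisfy $(-\frac12\Delta+\mathbf V(x))F=G$, where the
operators $\mathbf V(x)$ are bounded below by a locally bounded function $V(x)$.
Then $(-\frac12\Delta+V)\|F\|\le\|G\|$ in the sense of distributions.
\end{prop}

The last statement is It\^o's formula, applied to mollifications of $f$. For this
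formula and for the exponential martingale inequality, see \cite{RY}.

\begin{prop}\label{dynkin}
Let $x(t)$ be a diffusion with generator $\frac12\Delta+\mathbf b\cdot\nabla$,
where $\mathbf b$ is smooth on an open set $\Omega$. Suppose that it is stopped
at a bounded stopping time before it leaves a compact subset of $\Omega$. Let $f$
be Lipschitz, let $V,h$ be continuous, and suppose that
$\frac12\Delta f+\mathbf b\cdot\nabla f\ge Vf+h$ in $\Omega$ in the sense of
distributions. Then
\[
e^{-\int_0^tV}f(x(t))-\int_0^te^{-\int_0^sV}h(x(s))\,ds
\]
is a submartingale.
\end{prop}

\end{document}
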